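\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\CA}{\mathcal A}
\newcommand{\CI}{\mathcal I}
\newcommand{\CK}{\mathcal K}
\newcommand{\CL}{\mathcal L}
\newcommand{\CV}{\mathcal V}
\newcommand{\DD}{\mathfrak D}
\newcommand{\tQ}{\tilde Q}
\newcommand{\cc}{\mathsf c}
\newcommand{\nn}{\mathsf n}
\newcommand{\p}{\partial}

\title{Symmetry-enforced gaplessness and the $SU(2)$ parity anomaly in quantum lattice systems}
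\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the parity anomaly of $SU(2)$ rules out symmetric gapped states of lattice systems, without assuming that gapped phases are described by topological field theory. In two dimensions, the spin Hall conductance of every gapped $SU(2)$-invariant state is an even integer, whatever its topological order. Consequently a spin-degenerate band of odd Chern number has no gapped state invariant under spin rotations and particle-hole conjugation. In three dimensions we attach a sign to every gapped state invariant under spin rotations and time reversal, and show that it cannot change across a symmetric gapped interface. It equals $-1$ for the minimal topological superconductor of class CI. Thus no short-range interaction gives the surface of this superconductor a symmetric gapped ground state, as predicted by Wang and Senthil. The proofs apply the local Noether theorem of Kapustin and Sopenko to finite symmetry transformations.
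\end{abstract}

\section{Introduction}

An anomalous symmetry forbids a featureless ground state. When the anomaly has finite order it usually does not forbid a gap, because the system can keep its symmetry by developing topological order. Wang and Senthil \cite{WS} pointed out an exception and named it symmetry-enforced gaplessness. They argued that the surface of the minimal three-dimensional superconductor of class CI \cite{SRL} cannot be gapped in any way that respects spin rotations and time reversal. The same anomaly occurs in half-filled multicomponent Landau levels \cite{SKWS} and at the $SO(5)$ deconfined critical point \cite{WNMXS}.

These arguments describe a hypothetical gapped state by its anyons or by a topological quantum field theory (TQFT). There are now general obstructions to matching an anomaly by a TQFT \cite{CO,DYY}. But a gapped lattice Hamiltonian is not known to define a TQFT, and fracton models do not define one. As noted in \cite{AO}, excluding TQFTs is therefore weaker than proving gaplessness. On the lattice side, the Hall conductance is known to be an integer for a nondegenerate ground state on a torus \cite{HM}, for invertible states \cite{KS20}, and for states without anyons \cite{FH}. It is rational when the torus degeneracy or the number of anyon types is finite \cite{BBDF,BCFO}. These results restrict the topological order, while symmetry-enforced gaplessness is a claim about all topological orders at once. To our knowledge the prediction of Wang and Senthil has not been proved for lattice systems.

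In this paper we prove it. We consider spins and fermions with interactions of any strength that decay faster than any power of the distance. The only property of a ground state that we use is its spectral gap in infinite volume.

We first show that for every gapped $SU(2)$-invariant state in two dimensions, the Hall conductance of the charge $2S^3$ is an even multiple of $1/2\pi$ (Theorem \ref{thm:level}). In other words, the non-abelian Chern-Simons level cannot be fractionalized. This gives the lattice version of the statement about half-filled Landau levels (Theorem \ref{thm:band}).

We then define a sign $\iota(\psi)$ for every gapped state in three dimensions that is invariant under $SU(2)$ and time reversal (Theorem \ref{thm:index}). It is the expectation value of a single almost local unitary, and it does not change when this unitary is moved along an axis. For a class CI superconductor with winding number $\nu$ it equals $(-1)^{\nu/2}$ (Theorem \ref{thm:free}). Hence a superconductor with $\nu\equiv2\bmod 4$ has no symmetric gapped surface (Theorem \ref{thm:surface}).

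The key idea comes from the work of Kapustin and Sopenko \cite{KS}. A derivation that preserves a gapped state is a sum of almost local terms each of which preserves it, so it can be cut along a hyperplane without exciting the state. In \cite{KS} this is iterated at the level of Lie algebras, which produces real-valued invariants. We alternate cutting with exponentiation to a finite rotation, which produces discrete ones. The first cut inserts a $\pi$-flux, whose orientation in spin space is a point of a sphere. In two dimensions the level is twice the spin of this flux. In three dimensions a second cut places a monopole on the flux line, and $\iota$ is the Berry phase for rotating the monopole. Physically this phase is $e^{i\theta}$, as in the Witten effect \cite{Witten}. Derivations localized on regions were studied in \cite{AKY}, and a $\pi$-flux was used in \cite{BBR} to define the Fu-Kane-Mele index of invertible states.

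Section 2 fixes the setting, and Section 3 constructs the $\pi$-flux. Sections 4 and 5 treat two and three dimensions. The appendices contain the localization estimates and the free-fermion computation.

\section{Preliminaries}

\subsection{Observables}

The lattice is $\ZZ^d$ with $d=2$ or $3$. Every site carries the same matrix algebra, generated by finitely many fermion modes and a finite-dimensional spin. Either may be absent. The quasi-local algebra $\CA$ is the graded tensor product of these algebras, and $\CA_X$ is the subalgebra of a set $X$. We write $\Pi_X$ for the trace-preserving conditional expectation onto the algebra of the complement of $X$. All states are assumed to be even.

Let $B_j(r)$ be the open ball of radius $r$ around $j$, and put
\begin{equation}
\|A\|_{j,\alpha}=\|A\|+\sup_{r\ge0}\,(1+r)^\alpha\inf_{B\in\CA_{B_j(r)}}\|A-B\|,\qquad\alpha=0,1,2,\dots
\end{equation}
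An observable is almost local if these norms are finite. Such observables form a dense subalgebra $\CA_{al}$.

\subsection{Derivations}

A \emph{chain} is a family $b=(b_j)$ of even, traceless, anti-self-adjoint observables with $\sup_j\|b_j\|_{j,\alpha}<\infty$ for all $\alpha$. It defines a derivation $\p b=\sum_j[b_j,\cdot\,]$ of $\CA_{al}$. These derivations form a Lie algebra $\DD$. They are the uniformly almost local derivations of \cite{KS}. A Hamiltonian is an element of $\DD$, so it includes a factor of $i$. A subset of $\DD$ is \emph{bounded} if its elements have chains obeying common bounds.

We use the following consequence of the Lieb-Robinson bound \cite[Appendices D--F]{KS}. The proofs hold for even fermionic interactions as well, see \cite{NSY,BTW}.

\begin{prop}\label{prop:LR}
Every $F\in\DD$ generates a strongly continuous group $e^{sF}$ of automorphisms of $\CA$ which preserves $\CA_{al}$. Let $\Phi$ be one of the maps $F$, $e^{sF}$, or $\int u(s)e^{sF}ds$, where $u$ is piecewise continuous and decays faster than any power. For every $\alpha$ there are $\beta$ and $C$ such that $\|\Phi(A)\|_{j,\alpha}\le C\|A\|_{j,\beta}$. The constants are uniform in $j$, in bounded $s$, and in $F$ from a bounded set.
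\end{prop}

These maps act on derivations by acting on each component of a chain. Thus $F$ acts by the bracket and $e^{sF}$ acts by conjugation.

A \emph{region} is a product of $d$ sets, each equal to $\RR$, $[0,\infty)$, $(-\infty,0]$ or $\{0\}$. A chain is \emph{localized on} a region $X$ if $\|b_j\|$ decays faster than any power of $\dist(j,X)$. Let $\DD(X)$ consist of the derivations of such chains. Elements of $\DD(\{0\})$ are called \emph{summable}. We identify a summable $\p b$ with the traceless observable $\sum_jb_j$, so that it has an expectation value in any state.

Order $\ZZ^d$ lexicographically, and for $F=\p b$ define
\begin{equation}\label{eq:density}
\cc(F)_j=\Pi_{\{k<j\}}\sum_l(1-\Pi_{\{j\}})\,b_l .
\end{equation}
This is a variant of the brick expansion of \cite{KS}. The next three lemmas are proved in Appendix \ref{app:loc}.

\begin{lemma}\label{lma:density}
The family $\cc(F)$ is a chain which depends only on $F$, and $\p\cc(F)=F$. If $F\in\DD(X)$, then $\cc(F)$ is localized on $X$. In particular $\DD(X)\cap\DD(Y)=\DD(X\cap Y)$. The map $\cc$ commutes with translations and with linear or antilinear on-site automorphisms that preserve the grading.
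\end{lemma}

For a bounded real function $f$ on the lattice we define the truncation $F|_f=\p(f\cc(F))$. The indicator function of $\{x_i\ge0\}$ is denoted $\chi_i$.

\begin{lemma}\label{lma:loc}
Let $b$ be a chain localized on $Y$. If $F\in\DD(X)$, the chain $F(b_j)$ is localized on $X\cap Y$. If $F-F'\in\DD(X)$, so is the chain $e^{sF}(b_j)-e^{sF'}(b_j)$. In both lemmas the output bounds depend only on the input bounds.
\end{lemma}

We say that $F_n\to F$ \emph{locally} if the sequence is bounded and $\cc(F_n)_j\to\cc(F)_j$ in norm for each $j$.

\begin{lemma}\label{lma:cont}
Every bounded sequence in $\DD$ has a locally convergent subsequence. The maps of Proposition \ref{prop:LR}, acting on $\CA_{al}$ or on $\DD$, are jointly continuous in $F$ and in their argument with respect to local convergence. Truncation is continuous too. A locally convergent sequence of summable derivations with common localization bounds converges in norm.
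\end{lemma}

\subsection{Symmetries}

The group $SU(2)$ acts on each site, with even spin operators $S^a_j$. We put
\begin{equation}
Q^a_f=\sum_j[-2if(j)S^a_j,\,\cdot\,],
\end{equation}
and write $Q^a$ when $f=1$. Then $[Q^1,Q^2]=2Q^3$ and $e^{\pi Q^1/2}(Q^3)=-Q^3$. The automorphism $\zeta=e^{\pi Q^a}$ is the action of the center of $SU(2)$.

Time reversal is an antilinear on-site automorphism $\Theta$ which preserves the grading, commutes with $SU(2)$, and squares to the identity or to fermion parity. It is the same on every site. A state is $\Theta$-invariant if $\psi(\Theta(A))=\overline{\psi(A)}$. A Hamiltonian is $\Theta$-invariant if $\Theta H\Theta^{-1}=-H$. We call a state or a Hamiltonian \emph{symmetric} if it is invariant under both $SU(2)$ and $\Theta$.

\section{Flux insertion in gapped states}

\subsection{State-preserving derivations}\label{ssec:preserving}

\begin{definition}
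A state $\psi$ is a gapped ground state of $H\in\DD$, with gap at least $\Delta>0$, if
\begin{equation}\label{eq:gap}
-i\psi(A^*H(A))\ge\Delta\left(\psi(A^*A)-|\psi(A)|^2\right),\qquad A\in\CA_{al}.
\end{equation}
We call $\psi$ gapped if this holds for some $H$ and $\Delta$.
\end{definition}

Equivalently, the GNS vector $\Omega$ is a nondegenerate ground state of the GNS Hamiltonian, with gap at least $\Delta$. Such a state is pure \cite{BR}. The definition allows other ground states, anyons and fractons.

A derivation $F$ \emph{preserves} $\psi$ if $\psi\circ F=0$. Then $e^{sF}$ leaves $\psi$ invariant. An observable preserves $\psi$ if its inner derivation does.

Choose a real, even, rapidly decaying continuous function $w$ with $\int w=1$ and Fourier transform supported in $(-\Delta,\Delta)$. Let $\tilde w$ be the odd function equal to $-\int_s^\infty w$ for $s>0$. Put
\begin{equation}
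t=\int w(s)e^{sH}ds,\qquad\CI=\int\tilde w(s)e^{sH}ds .
\end{equation}
The spectral theorem and an integration by parts give
\begin{equation}\label{eq:filter}
t(A)\Omega=\psi(A)\Omega,\qquad F=t(F)+\CI([H,F]).
\end{equation}
So $t(F)$ preserves $\psi$ for every $F\in\DD$. Following Kitaev \cite{Kitaev}, put $h_j=t(\cc(H)_j)$. These observables preserve $\psi$, and $\p h=t(H)=H$.

The next lemma is the lowest-degree case of the exactness theorem of \cite{KS}, with localization kept track of.

\begin{lemma}\label{lma:noether}
Suppose $F\in\DD(X)$ preserves $\psi$. Then
\begin{equation}
\nn(F)_j=t(\cc(F)_j)-\CI(F(h_j))
\end{equation}
is a chain localized on $X$, each of its components preserves $\psi$, and $\p\nn(F)=F$.
\end{lemma}

\begin{proof}
Localization follows from Proposition \ref{prop:LR} and Lemma \ref{lma:loc}. The chain $F(h_j)$ represents $[F,H]$, so $\p\nn(F)=F$ by (\ref{eq:filter}). For any $B\in\CA_{al}$,
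\[
\psi([F(h_j),B])=\psi(F([h_j,B]))-\psi([h_j,F(B)])=0 .
\]
Thus $F(h_j)$ preserves $\psi$. So does $\CI(F(h_j))$, because $\psi$ is invariant under $e^{sH}$.
\end{proof}

\begin{remark}\label{rmk:average}
Condition (\ref{eq:gap}) is convex in $H$. By averaging, an $SU(2)$-invariant or symmetric gapped state has a Hamiltonian with the same invariance, gap and bounds. We always choose such a Hamiltonian. Conversely, if $H$ is $SU(2)$-invariant, then $Q^a=t(Q^a)$, so each gapped ground state of $H$ is $SU(2)$-invariant. This is Goldstone's theorem, cf.\ \cite{BTW}.
\end{remark}

The maps $t$ and $\nn$ then commute with $SU(2)$. If $H$ is symmetric, they also commute with $\Theta$. For $\nn$ this holds because both $\CI$ and $h_j$ change sign under $\Theta$.

\subsection{The $\pi$-flux}

Let $\psi$ be gapped and $SU(2)$-invariant. The derivation $[H,Q^a_{\chi_i}]=-[H,Q^a_{1-\chi_i}]$ is localized on both half-spaces. By Lemma \ref{lma:density} and (\ref{eq:filter}),
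\begin{equation}\label{eq:dress}
t(Q^a_{\chi_i})-Q^a_{\chi_i}\in\DD(\{x_i=0\}).
\end{equation}
We will use the $\psi$-preserving derivations
\begin{equation}
\tQ=t(Q^3_{\chi_1}),\qquad\tQ^a_+=t(Q^a_{\chi_2}),\qquad\tQ^a_-=Q^a-\tQ^a_+,
\end{equation}
and the automorphisms $D=e^{\pi\tQ}$ and $\zeta_1=e^{\pi Q^3_{\chi_1}}$. Note that $\tQ^a_\pm\in\DD(\{\pm x_2\ge0\})$ and $\psi\circ D=\psi$.

Both $D$ and $\zeta_1$ agree with the identity far to one side of $\{x_1=0\}$ and with $\zeta$ far to the other side. Applying Lemma \ref{lma:loc} to each side gives the following fact. If $b$ is a $\zeta$-invariant chain localized on $Y$, then
\begin{equation}\label{eq:wall}
D(b_j)-b_j\ \text{ and }\ \zeta_1(b_j)-b_j\ \text{ are localized on }Y\cap\{x_1=0\}.
\end{equation}
Since $\zeta$ is central in $SU(2)$, every derivation constructed below commutes with $\zeta$, and so does its chain $\cc$.

We interpolate between $D$ and $\zeta_1$ by setting
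\begin{equation}
G=\tQ+(Q^3_{\chi_1}-\tQ)|_{\chi_2},\qquad\rho=e^{\pi G}.
\end{equation}
By (\ref{eq:dress}),
\begin{equation}\label{eq:G}
G-\tQ\in\DD(\{x_1=0,\,x_2\ge0\}),\qquad G-Q^3_{\chi_1}\in\DD(\{x_1=0,\,x_2\le0\}).
\end{equation}
The state $\psi\circ\rho$ has a $\pi$-flux along $V=\{x_1=x_2=0\}$. It is more convenient to keep $\psi$ and conjugate the symmetry, so we put $R^a=\rho(Q^a)$. These derivations generate another action of $SU(2)$. Since $G$ commutes with $Q^3$, we have $R^3=Q^3$. The other two generators break the symmetry of $\psi$ only near $V$.

\begin{lemma}\label{lma:flux}
For $a=1,2$, the derivation $P^a=D(\tQ^a_-)+\tQ^a_+$ preserves $\psi$, and $X^a=R^a-P^a$ belongs to $\DD(V)$.
\end{lemma}

\begin{proof}
The first claim holds because $D$ and $\tQ^a_\pm$ preserve $\psi$. By (\ref{eq:G}) and Lemma \ref{lma:loc}, both $\rho(\tQ^a_-)-D(\tQ^a_-)$ and $\rho(\tQ^a_+)-\zeta_1(\tQ^a_+)$ belong to $\DD(V)$. Write $\tQ^a_+=Q^a_{\chi_2}+K$ with $K\in\DD(\{x_2=0\})$. The automorphism $\zeta_1$ acts on each site by a central element, so it fixes $Q^a_{\chi_2}$. Hence $\zeta_1(\tQ^a_+)-\tQ^a_+=\zeta_1(K)-K$, which lies in $\DD(V)$ by (\ref{eq:wall}). The sum of these three differences is $X^a$.
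\end{proof}

\section{Quantization of the spin Hall conductance}

\subsection{General case}

In this section $d=2$, so $V$ is a point and the $X^a$ are observables. Time reversal is not assumed.

\begin{lemma}\label{lma:hall}
Suppose $F_1,F_2\in\DD$ preserve $\psi$, commute with $Q^3$, and satisfy $K_i=F_i-Q^3_{\chi_i}\in\DD(\{x_i=0\})$. Then $[F_1,F_2]$ is summable, and
\begin{equation}
\sigma(\psi)=2\pi i\,\psi([F_1,F_2])
\end{equation}
does not depend on the choice of $F_1$ and $F_2$.
\end{lemma}

\begin{proof}
We have $[F_1,F_2]=[F_1,K_2]-[Q^3_{\chi_2},K_1]$. The chain $\cc(K_1)$ is annihilated by $Q^3$. Therefore $Q^3_{\chi_2}(\cc(K_1)_j)=-Q^3_{1-\chi_2}(\cc(K_1)_j)$ is localized at the origin, by Lemma \ref{lma:loc}. For the same reason $F_1(\cc(K_2)_j)$ is localized at the origin. Its components have zero expectation value, because $F_1$ preserves $\psi$. So $\sigma=-2\pi i\,\psi([Q^3_{\chi_2},K_1])$, which does not involve $F_2$. Exchanging the indices gives a formula that does not involve $F_1$.
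\end{proof}

One can take $F_1=\tQ$ and $F_2=\tQ^3_+$. Up to the choice of orientation, $\sigma/2\pi$ is the Hall conductance of the charge $2S^3$ \cite{KS20}. A filled spin-$\frac12$ band of Chern number $C$ has $|\sigma|=2|C|$.

\begin{theorem}\label{thm:level}
Every gapped $SU(2)$-invariant state on $\ZZ^2$ has $\sigma(\psi)\in2\ZZ$.
\end{theorem}

\begin{proof}
We show that $\psi([X^1,X^2])$ lies in $2i\ZZ$ and that it equals $-i\sigma$.

For the first claim put $P^3=Q^3$ and $X^3=0$. In the GNS representation, $e^{sP^a}$ is implemented by a unitary group that fixes $\Omega$. Its generator acts by $\hat P^aA\Omega=P^a(A)\Omega$ for $A\in\CA_{al}$. The bounded perturbation $\hat P^a+X^a$ generates a group that implements $e^{sR^a}$. Using Euler angles, we can therefore implement the whole $SU(2)$ action generated by the $R^a$. The GNS representation is irreducible, so the implementing unitaries form a continuous projective representation.

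Every such representation of $SU(2)$ lifts to a unitary one \cite{Bargmann}. The generators of the lift are $L^a=\hat P^a+X^a+c^a$ with imaginary constants $c^a$. They preserve $\CA_{al}\Omega$ and satisfy $[L^1,L^2]=2L^3$ on it. Since $L^3\Omega=c^3\Omega$ and $e^{2\pi L^3}=1$, we have $c^3\in i\ZZ$. Using $\hat P^a\Omega=0$ we obtain
\begin{equation}\label{eq:integer}
\psi([X^1,X^2])=\langle\Omega,[L^1,L^2]\Omega\rangle=2c^3\in2i\ZZ .
\end{equation}

For the second claim put $Z=[P^1,P^2]-2Q^3$. The relation $[R^1,R^2]=2Q^3$ shows that $Z$ is summable, with
\[
-Z=[X^1,X^2]+P^1(X^2)-P^2(X^1).
\]
Hence $\psi(Z)=-\psi([X^1,X^2])$. Now write $P^a=Q^a+E^a$, where $E^a=D(\tQ^a_-)-\tQ^a_-$. By (\ref{eq:wall}), $E^a\in\DD(\{x_1=0,x_2\le0\})$. Also write $[\tQ^1_-,\tQ^2_-]=2\tQ^3_-+M$. By (\ref{eq:dress}), $M\in\DD(\{x_2=0\})$. Expanding the bracket gives
\begin{equation}\label{eq:Z}
Z=[\tQ^1_+,E^2]-[\tQ^2_+,E^1]+\left(D(M)-M\right)+2\left(D(\tQ^3_-)-\tQ^3_-\right).
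\end{equation}
The first three terms come from the chains
\[
\tQ^1_+(\cc(E^2)_j),\qquad\tQ^2_+(\cc(E^1)_j),\qquad D(\cc(M)_j)-\cc(M)_j .
\]
These are localized at the origin by Lemma \ref{lma:loc} and (\ref{eq:wall}). Each of their components has zero expectation value, because $\tQ^a_+$ and $D$ preserve $\psi$. For the last term we use $[\tQ,Q^3]=0$ to write
\[
D(\tQ^3_-)-\tQ^3_-=-\int_0^\pi e^{s\tQ}\left([\tQ,\tQ^3_+]\right)ds .
\]
Its expectation value is $-\pi\psi([\tQ,\tQ^3_+])=i\sigma/2$. Thus $\psi(Z)=i\sigma$, and (\ref{eq:integer}) completes the proof.
\end{proof}

\begin{remark}
For a compact connected simple symmetry group, the non-abelian Hall conductance of \cite{KS} is an invariant quadratic form on the Lie algebra. It is therefore $k$ times the form that takes the value $2$ on the coroot of a long root. Theorem \ref{thm:level}, applied to the $SU(2)$ of that root, shows that the level $k$ is an integer for every gapped invariant state.
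\end{remark}

\subsection{Special case: half-filled Chern bands}

Consider fermions with one-particle space $\ell^2(\ZZ^2)\otimes\CC^N\otimes\CV$, where $\CV$ is a finite-dimensional representation of $SU(2)$. Let $s^3$ be the operator $2S^3$ on $\CV$, and put $\kappa=\frac12\Tr(s^3)^2$. A doublet has $\kappa=1$.

Let $\Lambda$ be a projection on $\ell^2(\ZZ^2)\otimes\CC^N$ whose kernel decays faster than any power of the distance. Its Chern number is
\begin{equation}
C(\Lambda)=2\pi i\Tr[\Lambda\chi_1\Lambda,\Lambda\chi_2\Lambda],
\end{equation}
and $\Lambda'=1-\Lambda$ has the opposite Chern number. The band algebra $\CA^\Lambda$ is generated by the annihilation operators $a(\varphi)$ with $\varphi$ in the range of $\Lambda\otimes1$. A \emph{projected Hamiltonian} is the derivation of a chain with components in $\CA^\Lambda$. Its gapped ground states are the states of $\CA^\Lambda$ that satisfy (\ref{eq:gap}) for almost local $A\in\CA^\Lambda$.

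Particle-hole conjugation is the antilinear automorphism $\Xi$ with $\Xi(a(\varphi))=a(\varphi)^*$. It preserves $\CA^\Lambda$ and commutes with $SU(2)$. Invariance under $\Xi$ is defined as for $\Theta$. For example, any interaction that is a real quadratic form in the traceless parts of the projected densities is $\Xi$-invariant.

\begin{theorem}\label{thm:band}
If $\kappa\,C(\Lambda)$ is odd, then no state of $\CA^\Lambda$ invariant under $SU(2)$ and $\Xi$ is a gapped ground state of a projected Hamiltonian. In particular, every gapped ground state of an $SU(2)$-invariant projected Hamiltonian breaks particle-hole symmetry.
\end{theorem}

\begin{proof}
Suppose such a state exists. By averaging, we may take its Hamiltonian to be invariant under $SU(2)$ and $\Xi$. Extend the state to a state $\psi$ of $\CA$ by leaving the other bands empty. Add the particle number of those bands to the Hamiltonian. Then $\psi$ is a gapped $SU(2)$-invariant ground state.

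For an anti-self-adjoint one-particle operator $y$, let $d(y)$ be the derivation $a(\varphi)\mapsto a(y\varphi)$. It commutes with $\Xi$. Define
\[
F_i^\Lambda=t\left(d(-i\Lambda\chi_i\Lambda\otimes s^3)\right),\qquad F_i'=d(-i\Lambda'\chi_i\Lambda'\otimes s^3).
\]
Both preserve $\psi$ and commute with $Q^3$. The Hamiltonian commutes with $d(-i\Lambda\otimes s^3)$, so the argument for (\ref{eq:dress}) shows that $t$ changes $d(-i\Lambda\chi_i\Lambda\otimes s^3)$ only by an element of $\DD(\{x_i=0\})$. The kernel of $\Lambda\chi_i\Lambda'$ also decays away from this line. Thus $F_i=F_i^\Lambda+F_i'$ satisfy the hypotheses of Lemma \ref{lma:hall}, and
\[
[F_1,F_2]=[F_1^\Lambda,F_2^\Lambda]+[F_1',F_2'] .
\]
The second term is $d(y)$ with $y=-[\Lambda'\chi_1\Lambda',\Lambda'\chi_2\Lambda']\otimes(s^3)^2$, and it is summable. Its traceless generator has expectation value $-\frac12\Tr y$ in the empty bands. It contributes $\kappa\,C(\Lambda')$ to $\sigma$.

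The first term is then summable too. It is an even observable that commutes with the fermions of the other bands, so it lies in $\CA^\Lambda$ \cite{AM}. It is fixed by $\Xi$, because $F^\Lambda_1$ and $F^\Lambda_2$ commute with $\Xi$. Its expectation value is therefore real. Since it is anti-self-adjoint, this expectation value is zero.

So $\sigma(\psi)=-\kappa\,C(\Lambda)$ is odd, contradicting Theorem \ref{thm:level}. The last statement follows as in Remark \ref{rmk:average}.
\end{proof}

\begin{remark}
The defining representations of $SU(n)$ and $Sp(n)$ have $\kappa=1$ for the $SU(2)$ of a long root. So Theorem \ref{thm:band} applies to lattice versions of the $SU(n)$ Landau levels of \cite{SKWS}. With $Sp(2)=Spin(5)$ it applies to lattice versions of the four-flavor Landau level used to study the $SO(5)$ critical point \cite{IMAZ}.
\end{remark}

\section{An invariant of gapped states in three dimensions}

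\subsection{General construction}\label{ssec:construction}

Let $d=3$, and let $\psi$ be a symmetric gapped state. Now $V$ is the third axis, with halves $V^\pm=V\cap\{\pm x_3\ge0\}$. Choose a function $f(x_3)$ with values in $[0,1]$ which equals $0$ for $x_3\ll0$ and $1$ for $x_3\gg0$. Define
\begin{equation}
G'=P^1+X^1|_f,\qquad\rho'=e^{\pi G'/2},\qquad R=\rho'(Q^3).
\end{equation}
By Lemma \ref{lma:flux},
\begin{equation}\label{eq:Gprime}
G'-P^1\in\DD(V^+),\qquad G'-R^1\in\DD(V^-).
\end{equation}
In physical terms, $\rho'$ reverses the orientation of the flux on one half of the flux line. We compare $R$ with
\begin{equation}
E_-=e^{\pi P^1/2}(Q^3),\qquad E_+=e^{\pi R^1/2}(Q^3).
\end{equation}
The first of these preserves $\psi$ because $P^1$ and $Q^3$ do. So does the second, because $\rho(Q^3)=Q^3$ implies $E_+=-Q^3$. Their difference $E=E_+-E_-$ lies in $\DD(V)$ by Lemma \ref{lma:loc}. We can therefore use Lemma \ref{lma:noether} to pass from one to the other:
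\begin{equation}
P=E_-+\p\left(f\nn(E)\right).
\end{equation}

\begin{lemma}\label{lma:Y}
The derivation $P$ preserves $\psi$, and $Y=P-R$ is summable.
\end{lemma}

\begin{proof}
The first claim follows from Lemma \ref{lma:noether}. By (\ref{eq:Gprime}) and Lemma \ref{lma:loc}, we have $E_--R\in\DD(V^+)$ and $E_+-R\in\DD(V^-)$. The two expressions
\[
Y=(E_--R)+\p\left(f\nn(E)\right)=(E_+-R)-\p\left((1-f)\nn(E)\right)
\]
show that $Y\in\DD(V^+)\cap\DD(V^-)=\DD(\{0\})$.
\end{proof}

Let $W_s$ be the unitary solution of
\begin{equation}\label{eq:W}
\frac{dW_s}{ds}=W_s\,e^{sR}(Y),\qquad W_0=1 .
\end{equation}
Then $\Ad W_s=e^{sP}\circ e^{-sR}$. The phase of $W_s$ is fixed by our convention that $Y$ is traceless.

\begin{lemma}
The number $\iota(\psi)=\psi(W_\pi)$ equals $1$ or $-1$.
\end{lemma}

\begin{proof}
Since $G'$ commutes with $\zeta$, we have $e^{\pi R}=\rho'\zeta\rho'^{-1}=\zeta$. Thus $\Ad W_\pi=e^{\pi P}\circ\zeta$ leaves $\psi$ invariant. By purity $\Omega$ is an eigenvector of $W_\pi$, so $|\psi(W_\pi)|=1$.

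The derivations $R$ and $P$ are obtained from the $Q^a_{\chi_i}$ and $Q^a$ by operations that commute with $\Theta$. Hence they commute with $\Theta$, and the traceless observable $Y$ is fixed by $\Theta$. By (\ref{eq:W}) so is $W_\pi$, and $\psi(W_\pi)$ is real.
\end{proof}

\begin{theorem}\label{thm:index}
The sign $\iota(\psi)$ does not depend on the choice of $H$, $w$ and $f$. It has the following properties.
\begin{itemize}
\item[(1)] It is multiplicative under stacking, and it equals $1$ for a product of symmetric pure on-site states.
\item[(2)] It is invariant under translations of $\psi$ along the third axis.
\item[(3)] Let $\psi_n$ be symmetric gapped ground states of a bounded sequence of Hamiltonians, with gaps at least $\Delta$. If $\psi_n\to\psi$ in the weak* topology, then $\psi$ is symmetric and gapped, and $\iota(\psi_n)=\iota(\psi)$ for all large $n$.
\end{itemize}
\end{theorem}

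\begin{proof}
The unitary $W_\pi$ is built from $H$, $w$ and $f$ alone. Suppose that $H_n\to H$ locally, and that $w_n$ and $f_n$ converge along line segments. The construction consists of finitely many of the operations in Lemma \ref{lma:cont}, so $R_n\to R$ and $Y_n\to Y$ locally. The localization of $Y_n$ was derived from Proposition \ref{prop:LR} and Lemmas \ref{lma:density} and \ref{lma:loc}, so its bounds are uniform in $n$. Hence $Y_n\to Y$ in norm, and (\ref{eq:W}) shows that $W_\pi$ converges in norm.

For a fixed $\psi$, any two admissible choices are joined by line segments of admissible choices. One first replaces both functions $w$ by one suited to the smaller gap, and then interpolates $H$ and $f$. Along these segments $\psi(W_\pi)$ is continuous and equal to $\pm1$, so it is constant.

(1) For a stack, use the sum of the two Hamiltonians. Every derivation in the construction is then the sum of those for the two factors, and $W_\pi$ is the product. For a product state, use an on-site Hamiltonian. Then $t(Q^a_{\chi_i})=Q^a_{\chi_i}$ and $\rho=D=\zeta_1$. It follows that $R^a=P^a=Q^a$ and $R=P=-Q^3$, so $W_\pi=1$.

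(2) Translating $\psi$, $H$ and $f$ together does not change $\psi(W_\pi)$, and $f$ is arbitrary.

(3) Take the Hamiltonians $H_n$ to be symmetric. Any subsequence has a further subsequence along which $H_n\to H$ locally. Inequality (\ref{eq:gap}) passes to the limit for local $A$ and extends to $\CA_{al}$ by continuity. So $\psi$ is a gapped ground state of $H$, and it is clearly symmetric. Along the subsequence, $W_\pi$ converges in norm, so $\iota(\psi_n)\to\iota(\psi)$.
\end{proof}

By (3), $\iota$ is constant along every weak*-continuous path of symmetric states with bounded Hamiltonians and a uniform gap. It is thus an invariant of phases. Combining (2) and (3) gives the following obstruction to gapped interfaces.

\begin{corollary}\label{cor:interface}
Let $\psi$ be a symmetric gapped state. Every weak* limit $\psi'$ of translates of $\psi$ along the third axis is symmetric and gapped, and $\iota(\psi')=\iota(\psi)$.
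\end{corollary}

\subsection{Special case: superconductors of class CI}

Consider fermions $a_{\mu\uparrow},a_{\mu\downarrow}$, where $\mu$ labels a site and one of $N$ orbitals. Time reversal acts by $\Theta(a_\uparrow)=a_\downarrow$ and $\Theta(a_\downarrow)=-a_\uparrow$. Let $q$ be an invertible translation-invariant operator on $\CL=\ell^2(\ZZ^3)\otimes\CC^N$ with rapidly decaying kernel and $q^T=q$. Let $H_q$ be $i$ times the commutator with
\begin{equation}
\sum_{\mu,\mu'}\operatorname{Re}q_{\mu\mu'}\left(a^*_{\mu\uparrow}a_{\mu'\uparrow}+a^*_{\mu\downarrow}a_{\mu'\downarrow}\right)+\sum_{\mu,\mu'}\operatorname{Im}q_{\mu\mu'}\left(a^*_{\mu\uparrow}a^*_{\mu'\downarrow}+a_{\mu'\downarrow}a_{\mu\uparrow}\right).
\end{equation}
This is a general gapped periodic Hamiltonian of class CI. It has a unique ground state $\psi_q$, which is quasi-free, symmetric and gapped \cite{BR}. Its band invariant is the winding number of the Fourier transform of $q$,
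\begin{equation}
\nu=\frac1{24\pi^2}\int_{T^3}\Tr\left(q^{-1}dq\right)^3,
\end{equation}
which is an even integer \cite{SRL}. The vacuum corresponds to $q=1$. For a finite-range example with $|\nu|=2$, take $N=2$ and $q(k)=g(k)g(-k)^T$, where $g(k)=2-\sum_i\cos k_i+i\sum_i\sigma_i\sin k_i$.

\begin{theorem}\label{thm:free}
$\iota(\psi_q)=(-1)^{\nu/2}$.
\end{theorem}

The proof is given in Appendix \ref{app:free}.

\subsection{Absence of gapped surfaces}

A surface may carry degrees of freedom that are absent from the bulk. To allow for them, we add to every site an arbitrary finite system of spins and fermions with an action of $SU(2)$ and $\Theta$. After enlarging it by a singlet level if necessary, we choose a symmetric on-site Hamiltonian $H_0$ for these systems with a nondegenerate even ground state.

\begin{definition}
A \emph{termination} of $H_q$ is any $H\in\DD$ whose translates along the third axis converge locally to $H_q+H_0$ in one direction and to $H_1+H_0$ in the other.
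\end{definition}

This includes $H_q$ on a half-space with arbitrary interactions in a surface layer of any thickness. It also includes interactions that fade into the bulk arbitrarily slowly. The surface need not be periodic. A plane of any orientation is covered, after relabeling the axes.

\begin{theorem}\label{thm:surface}
Let $\nu\equiv2\bmod4$. Then no symmetric state is a gapped ground state of a termination of $H_q$. In particular, every gapped ground state of an $SU(2)$-invariant termination breaks time reversal.
\end{theorem}

\begin{proof}
Suppose $\psi$ is such a state. Choose a weak* limit of its translates in each of the two directions. Passing to the limit in (\ref{eq:gap}) shows that these are ground states of $H_q+H_0$ and of $H_1+H_0$. Both Hamiltonians have unique ground states. By Theorem \ref{thm:free} and Theorem \ref{thm:index}(1), their signs are $-1$ and $1$. This contradicts Corollary \ref{cor:interface}. The last statement follows from Remark \ref{rmk:average}.
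\end{proof}

\begin{remark}
The bulk need not be free. By Corollary \ref{cor:interface}, no symmetric gapped state can approach a state with $\iota=-1$ on one side and a state with $\iota=1$ on the other. Either state may be interacting or topologically ordered.
\end{remark}

\begin{remark}
The condition on $\nu$ is expected to be sharp. According to \cite{WS}, the superconductor with $\nu=4$ is a nontrivial phase whose surface can be gapped by topological order. The sign $\iota$ does not detect this phase.
\end{remark}

\appendix

\section{Localization estimates}\label{app:loc}

We write $O(r^{-\infty})$ for a quantity that decays faster than any power of $r$, with uniform constants. Two elementary inequalities will be used:
\begin{gather}
\|A\|_{j,\alpha}\le2\|A\|^{1/2}\|A\|_{j,2\alpha}^{1/2},\label{eq:interp}\\
\dist(j,X\cap Y)\le\dist(j,X)+\dist(j,Y)\quad\text{for regions }X,Y.\label{eq:dist}
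\end{gather}
By (\ref{eq:interp}), all the norms $\|b_j\|_{j,\alpha}$ of a localized chain decay rapidly. Hence the maps of Proposition \ref{prop:LR} preserve localization. By (\ref{eq:dist}), a chain localized on $X$ and on $Y$ is localized on $X\cap Y$.

\begin{proof}[Proof of Lemma \ref{lma:density}]
On even observables, $\Pi_{\{j\}}$ is the average of conjugations by a finite group of unitaries $u$. This group is generated by the Majorana operators and the clock and shift matrices at $j$. So the sum in (\ref{eq:density}) is the average of $F(u)u^*$, which depends only on $F$. By Proposition \ref{prop:LR} it is almost local at $j$, uniformly in $j$. Conditional expectations do not increase the norms $\|\cdot\|_{j,\alpha}$, so $\cc(F)$ is a chain.

The norm of $(1-\Pi_{\{j\}})b_l$ is at most $2\|b_l\|$, and it is also $O(|j-l|^{-\infty})$. Summing over $l$ shows that $\cc(F)$ is localized on $X$ if $b$ is.

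For a traceless local $A$, the sum $\sum_j\Pi_{\{k<j\}}(1-\Pi_{\{j\}})A$ telescopes to $A$. By continuity the same holds for $A=b_l$. The commutator of $\Pi_{\{k<j\}}(1-\Pi_{\{j\}})b_l$ with a fixed local observable is both $O(|j-l|^{-\infty})$ and $O(|l|^{-\infty})$. So the sums over $j$ and $l$ can be interchanged, which gives $\p\cc(F)=F$.

Covariance holds because the lexicographic order is translation-invariant and the trace-preserving conditional expectations are unique.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lma:loc}]
Both chains are localized on $Y$ by Proposition \ref{prop:LR}. Let $r=\dist(j,X)$ and write $F(b_j)=\sum_k[\cc(F)_k,b_j]$. For $|k-j|\le r/2$, the norm of $\cc(F)_k$ is $O(r^{-\infty})$. The remaining commutators are $O(|k-j|^{-\infty})$. So $\|F(b_j)\|=O(r^{-\infty})$. The second statement follows from the first and from Duhamel's formula
\begin{equation}\label{eq:duhamel}
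e^{sF}(A)-e^{sF'}(A)=\int_0^se^{uF}(F-F')e^{(s-u)F'}(A)\,du . \qedhere
\end{equation}
\end{proof}

\begin{proof}[Proof of Lemma \ref{lma:cont}]
A set of observables that is bounded in all the norms $\|\cdot\|_{j,\alpha}$ is uniformly approximated by finite-dimensional algebras. It is therefore precompact in norm. By (\ref{eq:interp}), norm convergence in such a set implies convergence in all these norms. A diagonal argument extracts a componentwise convergent subsequence from any bounded sequence of chains.

If bounded chains converge componentwise, their derivations converge locally, by dominated convergence in (\ref{eq:density}). This proves the first claim and the continuity of truncation.

Let $F_n\to F$ locally and $A_n\to A$ in $\CA_{al}$. Dominated convergence gives $F_n(A_n)\to F(A)$ in norm. Then (\ref{eq:duhamel}) gives $e^{sF_n}(A_n)\to e^{sF}(A)$. Dominated convergence in $s$ gives the same for the integrated maps. Proposition \ref{prop:LR} supplies uniform bounds on all these observables, and applying the result to each component of a chain proves continuity on $\DD$.

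The last claim is dominated convergence in $\sum_j\cc(F_n)_j$.
\end{proof}

\section{The invariant of a free superconductor}\label{app:free}

\subsection{One-particle operators}

The fermion operators span a Hilbert space $\CK=\CL\otimes\CC^2\otimes\CC^2$. The last factor is the spin, with Pauli matrices $\sigma_a$. The middle factor, with Pauli matrices $\tau_a$, distinguishes the doublets $(a^*_\uparrow,a^*_\downarrow)$ and $(a_\downarrow,-a_\uparrow)$. Let $J$ be the antiunitary operator given by taking adjoints.

On $\CK$, the derivation $Q^a$ acts as $-i\sigma_a$, and $H_q$ acts as $i\hat h$ with
\[
\hat h=\operatorname{Re}q\otimes\tau_3+\operatorname{Im}q\otimes\tau_1 .
\]
One checks on the generators that $iJ\Theta=\tau_2$. Both $J$ and $\hat h$ exchange the eigenspaces $\CK_\pm$ of $\tau_2$, and $J$ anticommutes with $\hat h$. We identify $\CK_\pm$ with $\CL\otimes\CC^2$. Then $\sgn\hat h$ maps $\CK_+$ to $\CK_-$ by the unitary $v=q(q^*q)^{-1/2}$. This unitary acts trivially on spin and has winding number $\nu$.

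Apply the construction of Section \ref{ssec:construction} to $H_q$. Every operation in it maps quadratic expressions to quadratic expressions. So $G,G',R^1,P^1,R,P$ act on $\CK$ by bounded anti-self-adjoint operators, which we denote $g,g',r^1,p^1,r,p$. They commute with $J$ and $\Theta$, and so they are block diagonal. We indicate the blocks by subscripts $\pm$. A quadratic derivation preserves $\psi_q$ if and only if its operator commutes with $\sgn\hat h$. Thus
\begin{equation}\label{eq:intertwine}
vp_+=p_-v,\qquad vp^1_+=p^1_-v .
\end{equation}
The operator $p-r$ is trace class by Lemma \ref{lma:Y}. Put
\begin{equation}
m=\frac1{2i}\Tr(p_+-r_+).
\end{equation}
Theorem \ref{thm:free} follows from the three lemmas below.

\begin{lemma}
The number $m$ is an integer, and $\iota(\psi_q)=(-1)^m$.
\end{lemma}

\begin{proof}
Let $U_1$ be the group of unitaries on $\CK_+$ that differ from $1$ by a trace class operator. The winding of the determinant identifies $\pi_1(U_1)$ with $\ZZ$ \cite{Palais}.

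An anti-self-adjoint trace class operator $\lambda$ on $\CK_+$ extends to the operator $\lambda\oplus J\lambda J$ on $\CK$. This extension is the commutator with a traceless quadratic observable $\hat\lambda$. The observable is fixed by $\Theta$, and its norm is at most the trace norm of $\lambda$. Hence piecewise smooth paths in $U_1$ that start at $1$ lift continuously to paths of $\Theta$-invariant unitaries in $\CA$.

The lift of a loop ends at a central $\Theta$-invariant unitary, that is, at $\pm1$. This sign defines a homomorphism on $\pi_1(U_1)$. A generator of $\pi_1(U_1)$ is $e^{s\lambda}$ with $0\le s\le2\pi$, where $\lambda$ is $i$ times a rank-one projection. In this case $\hat\lambda=i(n-\frac12)$ for the occupation number $n$ of one mode, so $e^{2\pi\hat\lambda}=-1$. Thus a loop whose determinant winds $k$ times lifts to $(-1)^k$.

The path $W_s$ is the lift of $u_s=e^{sp_+}e^{-sr_+}$, and $\det u_s=e^{2ims}$. Since $\Ad W_\pi$ leaves $\psi_q$ invariant, $u_\pi$ commutes with the antiunitary $J'=J\sgn\hat h$ on $\CK_+$. Note that $J'^2=-1$.

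We can write $u_\pi=e^\lambda$ with $\lambda$ anti-self-adjoint, trace class and commuting with $J'$. Away from the eigenvalue $-1$, take the principal logarithm. The eigenspace of $-1$ is finite-dimensional and splits orthogonally as $L\oplus J'L$. Put $\lambda=i\pi$ on $L$ and $\lambda=-i\pi$ on $J'L$.

Since $\lambda$ commutes with $J'$, its trace vanishes, and $\hat\lambda$ preserves $\psi_q$. So $\Omega$ is an eigenvector of $\hat\lambda$. The eigenvalue is imaginary, and it is real by $\Theta$-invariance, so it is zero.

The path $u_s$ followed by $u_\pi e^{-s\lambda}$, $0\le s\le1$, is a loop whose determinant winds $m$ times. Hence $m\in\ZZ$ and $W_\pi e^{-\hat\lambda}=(-1)^m$. Applying this identity to $\Omega$ proves the lemma.
\end{proof}

Let $e=(1+\sigma_3)/2$, and define the unitary
\begin{equation}
v'=e^{-\pi g'_-/2}\,v\,e^{\pi g'_+/2}.
\end{equation}

\begin{lemma}
The compression $ev'e$ is a Fredholm operator on $\CL$, and $2m=\pm\Ind(ev'e)$.
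\end{lemma}

\begin{proof}
Conjugation by $J$ gives $\Tr(p_--r_-)=-\Tr(p_+-r_+)$. Together with (\ref{eq:intertwine}) this implies
\[
4im=\Tr(p_+-r_+)-\Tr(p_+-v^*r_-v)=\Tr(v^*r_-v-r_+).
\]
Substituting $r=-ie^{\pi g'/2}(2e-1)e^{-\pi g'/2}$ yields $2m=-\Tr(v'^*ev'-e)$. When the difference of the projections $v'^*ev'$ and $e$ is trace class, $ev'e$ is Fredholm and its index is this trace up to sign \cite{ASS}.
\end{proof}

\subsection{The index computation}

For a region $X$, let $I(X)$ be the norm closure of the bounded finite-range operators on $\CL$ supported within a bounded distance of $X$. It is an ideal in $I_0=I(\RR^3)$. We use the same notation for matrices over these ideals. A quadratic derivation in $\DD(X)$ acts by an element of $I(X)$.

Put $I_1=I(\{x_1=0\})$ and $I_2=I(V)$, and let $I_3$ be the compact operators. Let $I_k^\pm\subset I_k$ be the ideals of the halves $\pm x_{k+1}\ge0$ of the corresponding subspace. Then $I_k^++I_k^-=I_k$ and $I_k^+\cap I_k^-=I_{k+1}$ \cite{HRY}. The Mayer-Vietoris map
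\[
\delta_{k+1}:K_*(I_k)\to K_{*+1}(I_{k+1})
\]
takes the component of a class in $I_k^+/I_{k+1}$ and applies the index map or the exponential map to it.

We use one known fact. For a translation-invariant unitary $v$, the integer $\delta_3\delta_2\delta_1[v]\in K_0(I_3)$ is, up to sign, the pairing of $v$ with the fundamental class of the Brillouin torus \cite{EM}. This pairing is the winding number. Thus
\begin{equation}\label{eq:MV}
\delta_3\delta_2\delta_1[v]=\pm\nu .
\end{equation}

\begin{lemma}
$\Ind(ev'e)=\pm\nu$.
\end{lemma}

\begin{proof}
The derivation $G$ depends linearly and $SU(2)$-equivariantly on the generator $Q^3$. Hence $g=-iy\otimes\sigma_3$ for a self-adjoint operator $y=y_+\oplus y_-$ on $\CL\oplus\CL$. Since $\tQ$ preserves $\psi_q$, relations (\ref{eq:G}) give
\begin{equation}\label{eq:y}
y_\pm\equiv\chi_1\bmod I_1^-,\qquad y_-\equiv vy_+v^*\bmod I_1^+ .
\end{equation}
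It follows that the unitary $u=e^{-2\pi iy_-}e^{2\pi ivy_+v^*}$ is equal to $1$ modulo each of $I_1^\pm$. So $u\in1+I_2$.

We first show that $\Ind(ev'e)=\pm\delta_3[u]$. By (\ref{eq:Gprime}) and (\ref{eq:intertwine}), $v'\equiv v$ modulo $I_2^+$. Modulo $I_2^-$ we may replace $g'$ by $r^1=e^{\pi g}(-i\sigma_1)e^{-\pi g}$. Since $e^{\pi r^1/2}=-ie^{-2\pi iy\sigma_3}\sigma_1$, we get
\[
v'\equiv e^{-2\pi iy_-\sigma_3}\,v\,e^{2\pi iy_+\sigma_3}\bmod I_2^- .
\]
The spin-up block of the right-hand side is $uv$. Thus $(ev'e)v^*$ equals $1$ modulo $I_2^+$ and $u$ modulo $I_2^-$. It is therefore a lift of the positive component of $u$, and its index is $\pm\delta_3[u]$.

It remains to show that $[u]=\pm\delta_2\delta_1[v]$. The index map gives
\[
\delta_1[v]=\pm\left([v\chi_1v^*]-[\chi_1]\right).
\]
The positive component of this class is represented by the pair $(y_0,\chi_1)$, where
\[
y_0=\chi_1+\chi_2(v\chi_1v^*-\chi_1)\chi_2
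\]
is self-adjoint and is a projection modulo $I_2$. The exponential map then gives $\delta_2\delta_1[v]=\pm[e^{2\pi iy_0}]$. For $0\le s\le1$ put
\[
z_s=(1-s)\chi_1+sy_-,\qquad z'_s=(1-s)y_0+svy_+v^* .
\]
By (\ref{eq:y}), these operators are equal modulo $I_1^+$. Modulo $I_1^-$ they are the projections $\chi_1$ and $v\chi_1v^*$. So $e^{-2\pi iz_s}e^{2\pi iz'_s}$ is a path of unitaries in $1+I_2$. It joins $e^{2\pi iy_0}$ to $u$, and the lemma follows from (\ref{eq:MV}).
\end{proof}

\begin{thebibliography}{99}

\bibitem{WS} C. Wang and T. Senthil, Interacting fermionic topological insulators/superconductors in three dimensions, Phys. Rev. B 89 (2014) 195124, arXiv:1401.1142.

\bibitem{SRL} A. P. Schnyder, S. Ryu and A. W. W. Ludwig, Lattice model of a three-dimensional topological singlet superconductor with time-reversal symmetry, Phys. Rev. Lett. 102 (2009) 196804.

\bibitem{SKWS} I. Sodemann, I. Kimchi, C. Wang and T. Senthil, Composite fermion duality for half-filled multicomponent Landau levels, Phys. Rev. B 95 (2017) 085135.

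\bibitem{WNMXS} C. Wang, A. Nahum, M. A. Metlitski, C. Xu and T. Senthil, Deconfined quantum critical points: symmetries and dualities, Phys. Rev. X 7 (2017) 031051.

\bibitem{CO} C. C\'ordova and K. Ohmori, Anomaly obstructions to symmetry preserving gapped phases, arXiv:1910.04962.

\bibitem{DYY} A. Debray, M. Yu and W. Ye, Symmetric gapped states and symmetry-enforced gaplessness in 3-dimensions, arXiv:2602.12335.

\bibitem{AO} T. Ando and K. Ohmori, Enforced gaplessness by combining non-anomalous symmetries, arXiv:2611.03164.

\bibitem{HM} M. B. Hastings and S. Michalakis, Quantization of Hall conductance for interacting electrons on a torus, Commun. Math. Phys. 334 (2015) 433.

\bibitem{KS20} A. Kapustin and N. Sopenko, Hall conductance and the statistics of flux insertions in gapped interacting lattice systems, J. Math. Phys. 61 (2020) 101901.

\bibitem{FH} Fractional Hall conductance in quantum spin systems, arXiv:2612.10740.

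\bibitem{BBDF} S. Bachmann, A. Bols, W. De Roeck and M. Fraas, Rational indices for quantum ground state sectors, J. Math. Phys. 62 (2021) 011901.

\bibitem{BCFO} S. Bachmann, M. Corbelli, M. Fraas and Y. Ogata, Tensor category describing anyons in the quantum Hall effect and quantization of conductance, preprint (2024).

\bibitem{KS} A. Kapustin and N. Sopenko, Local Noether theorem for quantum lattice systems and topological invariants of gapped states, J. Math. Phys. 63 (2022) 091903.

\bibitem{Witten} E. Witten, Dyons of charge $e\theta/2\pi$, Phys. Lett. B 86 (1979) 283.

\bibitem{AKY} A. Artymowicz, A. Kapustin and B. Yang, A mathematical theory of topological invariants of quantum lattice systems, preprint (2024).

\bibitem{BBR} S. Bachmann, A. Bols and M. Rahnama, Many-body Fu-Kane-Mele index, preprint (2024).

\bibitem{NSY} B. Nachtergaele, R. Sims and A. Young, Lieb-Robinson bounds, the spectral flow, and stability of the spectral gap for lattice fermion systems, Contemp. Math. 717 (2018) 93.

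\bibitem{BTW} L. Becker, S. Teufel and M. Wesle, Automorphic equivalence within gapped phases of infinitely extended fermion systems, preprint (2025).

\bibitem{BR} O. Bratteli and D. W. Robinson, Operator algebras and quantum statistical mechanics 2, 2nd ed., Springer, 1997, Section 5.3.3.

\bibitem{Kitaev} A. Kitaev, Anyons in an exactly solved model and beyond, Ann. Phys. 321 (2006) 2.

\bibitem{Bargmann} V. Bargmann, On unitary ray representations of continuous groups, Ann. Math. 59 (1954) 1.

\bibitem{AM} H. Araki and H. Moriya, Equilibrium statistical mechanics of fermion lattice systems, Rev. Math. Phys. 15 (2003) 93.

\bibitem{IMAZ} M. Ippoliti, R. S. K. Mong, F. F. Assaad and M. P. Zaletel, Half-filled Landau levels: a continuum and sign-free regularization for three-dimensional quantum critical points, Phys. Rev. B 98 (2018) 235108.

\bibitem{Palais} R. S. Palais, On the homotopy type of certain groups of operators, Topology 3 (1965) 271.

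\bibitem{ASS} J. Avron, R. Seiler and B. Simon, The index of a pair of projections, J. Funct. Anal. 120 (1994) 220.

\bibitem{HRY} N. Higson, J. Roe and G. Yu, A coarse Mayer-Vietoris principle, Math. Proc. Cambridge Philos. Soc. 114 (1993) 85.

\bibitem{EM} E. E. Ewert and R. Meyer, Coarse geometry and topological phases, Commun. Math. Phys. 366 (2019) 1069, arXiv:1802.05579.

\end{thebibliography}

\end{document}
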